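\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\W{\mathbb{W}}
\def\s{\mathbb{S}}
\def\Aff{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\CC{\mathbb{C}}
\def\bG{\mathbf{G}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cV{\mathcal{V}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\def\RG{R\Gamma}
\def\perf{\mathrm{perf}}
\def\GL{\mathrm{GL}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator*{\colim}{colim}

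\begin{document}

\title[The generating hypothesis for $K(n)$-local homotopy]
{The generating hypothesis for $K(n)$-local homotopy groups
and chromatic splitting in large height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an essential map of finite $p$-local spectra is non-zero on
$K(n)$-local homotopy groups for all sufficiently large $n$. Thus, at every
prime, the analogue of Freyd's generating hypothesis holds for the $K(n)$-local
homotopy groups of all heights taken together.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$. Write $K(n)$ for Morava $K$-theory, $E_n$ for the Lubin--Tate
spectrum over a large finite field with Witt vectors $\W$, and $\s_n$ for the
automorphism group of the Honda formal group of height $n$. For a finite
spectrum $X$ there is, by \cite{DH}, a spectral sequence
\begin{equation}\label{descent}
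H^s(\s_n,(E_n)_tX)\Longrightarrow \W\otimes\pi_{t-s}L_{K(n)}X\ .
\end{equation}
The constants in $(E_n)_0$ contribute the cohomology of the group $\s_n$ itself.
Topologically they give a natural map
$$
c\colon \pi_*X^{B\s_n}\longrightarrow \W\otimes\pi_*L_{K(n)}X
$$
from the continuous stable cohomotopy of $B\s_n$ with coefficients in $X$.

Goerss, Henn and Mahowald \cite{GHM} found that for $n=2$ and $p=3$ the rational
homotopy of $L_{K(n)}S^0$ is exterior on two classes, and they deduced Hopkins'
chromatic splitting conjecture in that case. By \cite{BSSW} the constants account
for the rational homotopy at all heights. In this paper we keep $p$ fixed, let
$n$ grow, and study the torsion in the image of $c$. There is enough of it to
detect every map of finite spectra.

\begin{thm}\label{main}
Let $f\colon X\to Y$ be a map of finite $p$-local spectra which is not
null-homotopic. Then there are integers $d$ and $n_0$ such that
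$$
f_*\colon \pi_dL_{K(n)}X\longrightarrow\pi_dL_{K(n)}Y
$$
is non-zero for all $n\geq n_0$.
\end{thm}

This is what two old conjectures predict when they are combined. Freyd's
generating hypothesis \cite{Freyd} says that $f$ is non-zero on some element of
$\pi_*X$. The weak form of the chromatic splitting conjecture \cite{Hovey} implies
that the image of this element survives in $\pi_*L_{K(n)}Y$ for large $n$. Neither
conjecture is available. The first is open; the chromatic approach to it, due to
Devinatz and Hopkins, was carried out at height one in \cite{Dev}. The second is
false \cite{OA3}, although Minami obtained splittings for long intervals of
heights (see \cite[\S5]{Bsurvey}) and a filtered form of the conjecture holds for
$p>n+1$ \cite{OA2}. The generating hypothesis is also known to fail within each
single $K(n)$-local category \cite{Barthel}, and Ma and Xu have disproved its
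algebraic analogues \cite{MX}.

One reason for the interest in Hopkins' conjecture was that it would make a
$p$-complete finite spectrum a retract of the product of its own
$K(n)$-localizations. Theorem \ref{main} shows that the localizations of the
sphere already suffice.

\begin{cor}\label{retract}
The $p$-completion of any finite spectrum is a retract of a product of spectra
of the form $\Sigma^dL_{K(n)}S^0$. The heights $n$ may be taken from any given
infinite set.
\end{cor}

We do not prove Freyd's hypothesis itself. The elements which detect $f$ lie in
the image of $c$, and they need not come from $\pi_*X$.

The proof has two parts. The first is a substitute for chromatic splitting. It
says that $c$ is injective in a range which grows with $n$. Write $C(S,Y)$ for
the spectrum of locally constant functions from a profinite set $S$ to a
spectrum $Y$, so that $Y^{B\s_n}=\Tot C(\s_n^\bullet,Y)$, and write $L_m$ for
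localization at the Johnson--Wilson spectrum $E(m)$.

\begin{thm}\label{inject}
Fix integers $m\geq 1$ and $e\geq0$. The following holds for all sufficiently large
$n$. If $Y$ is a finite $p$-torsion spectrum and $x\in\pi_*Y^{B\s_n}$ has non-zero
image in $\pi_*\Tot_eC(\s_n^\bullet,L_mY)$, then $c(x)\neq0$.
\end{thm}

The second part shows that the stable cohomotopy of $B\s_n$ detects $f$ on a
skeleton whose dimension does not depend on $n$. The Segal conjecture provides
such classes on suitable finite $p$-groups. These groups do not embed in $\s_n$,
but they act on the ordinary $p$-divisible group of height $n$. We show that the
whole moduli stack of one-dimensional $p$-divisible groups of height $n$ has the
cohomology of $B\s_n$ in degrees less than $n$, and this moves the classes over.

Two recent results are essential inputs. They are the countability theorem
behind the finite generation of $\pi_*L_{K(n)}S^0$ in \cite{OA1}, and the
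two-tower isomorphism in characteristic $p$ of \cite{BMR}. We state them as
Theorems \ref{countable} and \ref{twotower}. From \cite{OA1} we also borrow the
use of compact supports, of contraction by Frobenius, and of the finiteness of
countable compact groups. A comparison between the cohomology of $\s_n$ and of
general linear groups appears, for $p>n+1$, in \cite{OA2}. Our range is the
opposite one.

Section 2 collects the background. In section 3 we compare Lubin--Tate space
with the moduli of $p$-divisible groups, and in section 4 we deduce Theorem
\ref{inject}. Section 5, which is independent of sections 2--4, constructs the
cohomotopy classes. Theorem \ref{main} and Corollary \ref{retract} are proved in
section 6.

\section{Background}

Let $n\geq2$, let $k$ be a sufficiently large finite field containing $\F_{p^t}$
for all $t\leq n$, and let $\W=W(k)$. Let $H_t$ be the Honda formal group of
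height $t$ over $k$. We abbreviate
$$
G=\s_n,\qquad E=E_n,\qquad \Lambda=E_0/p=k[[u_1,\dots,u_{n-1}]]\ .
$$

Let $S_\W$ be the spherical Witt vectors of $k$, a finite wedge of $p$-complete
spheres. By \cite{DH} the $K(n)$-local Amitsur complex of $S_\W\to E$ is a
cosimplicial $E_\infty$-ring $B^\bullet$ with
$$
\pi_*B^j=\mathrm{Map}_{\mathrm{cts}}(G^j,E_*),\qquad
\Tot B^\bullet\simeq S_\W\wedge L_{K(n)}S^0\ .
$$
Each $B^j$ is Landweber exact. The algebra $A^j=C(G^j,S_\W)$ is ind-\'etale over
$S_\W$, so the inclusion of the locally constant functions lifts uniquely to a
map $A^\bullet\to B^\bullet$. Smashing with $X$ and totalizing gives $c$.

\subsection*{Two moduli stacks}
Let $\cM$ be the stack of one-dimensional formal groups over $\W$-algebras,
$\omega$ its line bundle of invariant differentials, and
$I_t=(p,v_1,\dots,v_{t-1})$. Let $\cB$ be the stack of $p$-divisible groups of
height $n$ and dimension one over $k$-algebras. Formal completion is a map
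$\cB\to\cM$. We write $\cM_t$ and $\cB_t$ for the closed substacks defined by
$I_t$, and $\cO_t$ for the structure sheaf of either. We write $\cM_t^\circ$ and
$\cB_t^\circ$ for the open parts where $v_t$ is invertible. The stack $\cB_{n+1}$
is empty. A \emph{sheaf} on $\cM$ or $\cB$ is always quasi-coherent.

Both stacks have affine diagonal. The map $\Spec E_0\to\cM$ is flat and covers
the heights at most $n$. The universal deformation is versal for each truncation
of the $p$-divisible group \cite{Ill}. Hence $\Spec\Lambda\to\cB$ is flat; it is
also surjective. We write $Z_\bullet$ for its \v Cech nerve, which computes
$\RG(\cB,-)$. A sheaf on $\cB$ is \emph{coherent} if it is finitely generated over
$\Lambda$. Since $\Lambda$ is Noetherian, every sheaf on $\cB$ is the union of its
coherent subsheaves.

The simplicial scheme $\cX_\bullet=\Spec\pi_0B^\bullet$ is flat over $\cM$, and its
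reduction modulo $p$ is flat over $\cB$. For a sheaf $N$ on either stack let
$\RG(\cX,N)$ be the complex of sections of $N$ over this simplicial scheme. It is
exact in $N$ and commutes with filtered colimits. For coherent $N$ it is the
complex of continuous cochains of $G$ with values in $N(\Lambda)$.

By Lazard's theorem $\cM_t^\circ=B\s_t$. For the strata of $\cB$ put $r=n-t$ and
$\bG_t=H_t\times(\Q_p/\Z_p)^r$. The automorphism group scheme of $\bG_t$ is
$$
\Aut(\bG_t)=V_t\rtimes J_t,\qquad V_t=(T_pH_t)^r,\qquad J_t=\s_t\times\GL_r(\Z_p)\ .
$$
Let $t<n$. Trivializations of the formal group and of the \'etale Tate module
form a $J_t$-torsor over $(\Lambda/I_t)[u_t^{-1}]$. An open subgroup $U\subseteq J_t$
therefore defines a finite \'etale extension $B_U$ of this ring. Lifting a basis
of the \'etale $p^l$-torsion to the $p$-divisible group amounts to adjoining all
$p^{tl}$-th roots. See \cite{Str}, or \cite[Proposition 3.1]{OA2}, whose proof
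does not use the restriction on $p$ in force there. It follows that the fibre of
$\Spec\Lambda\to\cB$ over the point $\bG_t$ is
\begin{equation}\label{igusa}
\Spec\ \colim_U\,(B_U)_\perf\ ,
\end{equation}
where $(-)_\perf$ is the colimit along Frobenius. For $t=n$ the fibre is $G$. In
either case it is faithfully flat over the stratum, so
$\cB_t^\circ=B\Aut(\bG_t)$.

\begin{rem}\label{relperf}
The fibres just described are perfect. A map of flat $\Lambda$-modules which is an
isomorphism on all fibres is an isomorphism, so the relative Frobenius of $Z_j$
over $\Lambda$ is an isomorphism. The same holds for $\cX_j$ modulo $p$, as one sees
from the $p$-basis $u_1,\dots,u_{n-1}$. Hence, if $N$ is a sheaf of commutative
algebras on $\cB$, possibly without unit, then the perfections of its modules of
sections form a sheaf $N_\perf$. Both $H^*(\cB,N_\perf)$ and $H^*(\cX,N_\perf)$ are the
colimits along Frobenius of the corresponding groups for $N$.
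\end{rem}

Let $\cC_t$ be the direct image of $k$ along $H_t\colon\Spec k\to\cM$, and let
$\cR_t$ be the direct image of $k$ along $\bG_t\colon\Spec k\to\cB$. These are the
regular representations of the automorphism groups. We use the following
d\'evissage repeatedly. Here $D^{\geq b}$ denotes the complexes of abelian groups
with no cohomology in degrees less than $b$.

\begin{lem}\label{devissage}
Let $\Phi$ be a functor from sheaves on $\cM$ to $D^{\geq-1}$ which takes short
exact sequences to triangles and commutes with filtered colimits.

(a) If $\Phi(\cC_t)\in D^{\geq b}$, then $\Phi(N)\in D^{\geq b}$ for every $I_t$-power
torsion sheaf $N$ on which $v_t$ acts invertibly.

(b) Suppose $\Phi(\cC_t)\in D^{\geq b}$ for $a\leq t\leq m$. Let $N$ be an $I_a$-power
torsion module over a sheaf of algebras in which $I_{m+1}$ is the unit ideal.
Then $\Phi(N)\in D^{\geq b}$.

The same statements hold on $\cB$, with $\cR_t$ in place of $\cC_t$.
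\end{lem}

\begin{proof}
In (a), extensions and filtered colimits reduce us to the case $I_tN=0$. Then $N$
is a representation of the automorphism group, and its cobar resolution consists
of direct sums of copies of the regular representation.

For (b) use descending induction on $a$, starting from $a=m+1$, where $N=0$. Again
we may assume $I_aN=0$. Part (a) applies to $v_a^{-1}N$, and the inductive
hypothesis applies to the kernel and cokernel of $N\to v_a^{-1}N$.
\end{proof}

\subsection*{The two inputs}
The first input is the central step of \cite{OA1}; see \S1.3 there. Cochains with
values in $B_U$ are continuous and have bounded denominators, as in our
definition of $\RG(\cX,-)$.

\begin{thm}[\cite{OA1}]\label{countable}
Let $p$ be any prime and $1\leq t<n$. For a cofinal family of open subgroups
$U\subseteq J_t$, all the groups $H^s(G,B_U)$ are countable.
\end{thm}

For the second we use the $v$-topology \cite{Sdiam}. Let $C$ be the tilt of $\CC_p$
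and let $\pi\in C$ be a pseudo-uniformizer with $\cO_C/\pi=\cO_{\CC_p}/p$. If $\cY$ is
a stack which is affine over $\cB$, let $\cY_C$ be the $v$-stack on perfectoid
spaces over $C$ associated to
$$
(R,R^+)\longmapsto\cY(R^\circ)\ .
$$
If $\cY=\Spec A$, then $\cY_C$ is affinoid perfectoid with ring of functions
$A_\perf\widehat\otimes_kC$. Its cohomology with coefficients in $\cO^+/\pi$ is almost
isomorphic to $A_\perf\otimes_k\cO_C/\pi$, in degree zero. A faithfully flat map of
affine schemes gives a surjection of affinoid perfectoid spaces, hence a
$v$-cover. So the cohomology of $\cY_C$ can always be computed from
$\cY\times_\cB Z_\bullet$.

Let $\cN_t$ be the $v$-sheaf over $C$ of $p$-divisible groups over $R^\circ$ together
with an isomorphism to $\bG_t$ over $R$.

\begin{thm}[{\cite[\S2]{BMR}; see also \cite{GIZ}}]\label{twotower}
The sheaf $\cN_t$ is the Banach--Colmez space of extensions of $\cO(1/t)$ by $\cO^r$
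on the Fargues--Fontaine curve. Thus
$$
\cN_t\cong \Aff^r/F^r\ ,
$$
where $\Aff^r$ is analytic affine space over $\CC_p$ and $F\subseteq\CC_p$ is the
unramified extension of $\Q_p$ of degree $t$, acting by translation.
\end{thm}

\section{The comparison with the moduli of $p$-divisible groups}

The quotient of Lubin--Tate space by $G$ is the formal neighborhood of the closed
point of $\cB$. The goal of this section is the following theorem of Lefschetz
type.

\begin{thm}\label{lefschetz}
For every sheaf $N$ on $\cB$, the map $H^s(\cB,N)\to H^s(\cX,N)$ is an isomorphism
for $s<n$.
\end{thm}

We will find, on each stratum, enough sheaves for which both sides vanish. We
treat $\cX$ first.

\begin{lem}\label{finite}
Let $N$ be a coherent sheaf on $\cB$. Then $H^s(\cX,N)$ is finite for all $s$. If
$N$ is a commutative algebra without unit and $N\cdot N\subseteq I_nN$, then
Frobenius acts nilpotently on $H^s(\cX,N)$.
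\end{lem}

\begin{proof}
By \eqref{igusa}, $H^s(\cX,\cR_t)$ is a countable colimit of the groups in Theorem
\ref{countable} if $t<n$, and $\RG(\cX,\cR_n)=k$. The argument of Lemma
\ref{devissage}, applied to countably generated sheaves, involves only countable
sums and colimits. It shows that $H^s(\cX,N)$ is countable for all such sheaves.
If $N$ is coherent, then
$$
H^s(\cX,N)=\lim_jH^s(\cX,N/I_n^jN)
$$
is profinite, hence finite. It therefore injects into $H^s(\cX,N/I_n^jN)$ for some
$j$. Under the last hypothesis the $j$-th power of Frobenius maps $N$ into $I_n^jN$,
so it is zero on $H^s(\cX,N)$.
\end{proof}

Now fix $t<n$ and an open subgroup $U\subseteq J_t$. Let $\cR_U$ be the direct image
on $\cB$ of the structure sheaf of $B(V_t\rtimes U)$. Its value on $\Lambda$ is $B_U$,
and \eqref{igusa} says that
\begin{equation}\label{regular}
\cR_t=\colim_U\,(\cR_U)_\perf\ .
\end{equation}
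Call a coherent subsheaf $N\subseteq\cR_U$ a \emph{small lattice} if $v_t^{-1}N=\cR_U$
and $N\cdot N\subseteq I_{t+1}N$. Small lattices exist: take any coherent subsheaf
with the first property and multiply it by a high power of $I_{t+1}$. If $U=J_t$,
the ideal $I_{t+1}\cO_t$ is one.

\begin{prop}\label{support}
If $N\subseteq\cR_U$ is a small lattice, then $H^s(\cB,N_\perf)=0$ for $s<r(t+2)$. In
particular this group vanishes for $s\leq n$.
\end{prop}

\begin{proof}
We first identify these groups with compactly supported cohomology. The sheaf
$\cA=\cO_t+N$ is a finite $\cO_t$-algebra, and $N_\perf$ is the radical of the ideal of
$\cA_\perf$ generated by $v_t$. Let $\cY$ be the relative spectrum of $\cA$. The
absolute value $|v_t|$ is well defined at rank one points of $\cY_C$. Let
$K_a\subseteq\cY_C$ be the closed set of points whose rank one generalization
satisfies $|v_t|\geq|\pi|^a$. It is quasi-compact.

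On each affinoid $(\cY\times_\cB Z_j)_C$ the complements of the $K_a$ are cofinal with
the rational subsets $|v_t|\leq|\pi|^a$. The limit of these is the Zariski closed
subspace defined by $N_\perf$. Cohomology with coefficients in $\cO^+/\pi$ takes this
limit to a colimit. Taking fibres and totalizing over $j$ gives an almost
isomorphism
\begin{equation}\label{almost}
\RG(\cB,N_\perf)\otimes_k\cO_C/\pi\ \simeq\ \colim_a\RG_{K_a}(\cY_C,\cO^+/\pi)\ .
\end{equation}
It is enough to show that the right side almost vanishes in degrees less than
$r(t+2)$.

The sets $K_a$ lie in the open substack where $v_t\neq0$. A point of this substack
is a $p$-divisible group over $R^\circ$, lying in $\cB_t^\circ$ over $R$, with an algebra
map from $\cA$ to $R^\circ$. Since $R^\circ$ is integrally closed in $R$, such a map is
the same as a level $U$ structure over $R$. Since $R$ is perfect, the
connected-\'etale sequence over $R$ splits uniquely. So the open substack is
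$[\cN_t/U]$, and the $K_a$ are cofinal among its quasi-compact closed subsets. Using
the \v Cech nerve of $\cN_t\to[\cN_t/U]$, we are reduced to showing that
$$
H^s_c(\cN_t\times S,\cO^+/\pi)\ \text{ is almost zero for } s<r(t+2)
$$
for every profinite set $S$. Here $H_c^*$ is the colimit over quasi-compact closed
supports.

We use Theorem \ref{twotower} and drop the coefficients from the notation. Let
$D_i\subseteq\Aff^r$ be the closure of the polydisc of radius $p^i$, and let
$F_i=F^r\cap D_i=(p^{-i}\cO_F)^r$. For $j\leq i$ let $T_{j,i}$ be the cohomology of
$(\Aff^r/F_j)\times S$ with supports in $(D_i/F_j)\times S$. Enlarging the support
gives maps $T_{j,i}\to T_{j,i+1}$, and the trace along the finite \'etale cover
$\Aff^r/F_j\to\Aff^r/F_{j+1}$ gives maps $T_{j,i}\to T_{j+1,i}$. The \'etale map
$\Aff^r/F_i\to\cN_t$ is an open immersion near $D_i/F_i$, and the images of the $D_i$
are cofinal among the quasi-compact closed subsets. Therefore
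$$
H^*_c(\cN_t\times S)=\colim_iT_{i,i}=\colim_j\ H^*_c((\Aff^r/F_j)\times S)\ .
$$

By the primitive comparison theorem \cite{Shodge} for $\PP^r$ and $\PP^{r-1}$, the
compactly supported cohomology of $\Aff^r$ is almost $\cO_C/\pi$, in degree $2r$.
Translations act trivially on it. So, almost,
$$
H^s_c((\Aff^r/F_j)\times S)\cong H^{s-2r}(F_j,\F_p)\otimes C(S,\cO_C/\pi)\ ,
$$
and the traces become the transfers from $F_j=pF_{j+1}$ to $F_{j+1}$. These groups are
free $\Z_p$-modules of rank $rt$, so the transfer is zero in degrees less than
$rt$. This proves the first statement. The second follows from $rt\geq n-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lefschetz}]
Let $\Phi(N)$ be the cone of $\RG(\cB,N)\to\RG(\cX,N)$. By Lemma \ref{devissage}.b it
suffices to show that $\Phi(\cR_t)\in D^{\geq n}$ for $1\leq t\leq n$. We use descending
induction on $t$. For $t=n$ both complexes are $k$.

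Let $t<n$ and let $N\subseteq\cR_U$ be a small lattice. Lemma \ref{finite} and Remark
\ref{relperf} give $\RG(\cX,N_\perf)=0$, so $\Phi(N_\perf)\in D^{\geq n}$ by Proposition
\ref{support}. The quotient $(\cR_U)_\perf/N_\perf$ is $I_{t+1}$-power torsion, so $\Phi$
takes it into $D^{\geq n}$ by induction and Lemma \ref{devissage}.b. Hence
$\Phi((\cR_U)_\perf)\in D^{\geq n}$, and \eqref{regular} finishes the proof.
\end{proof}

We will also need a version with constant coefficients. Note that $(\cB_n)_C$ is the
classifying stack $BG$ over $C$.

\begin{cor}\label{connected}
If $M$ is an abelian group killed by a power of $p$, then the relative cohomology
$H^s(\cB_C,BG;M)$ vanishes for $s\leq n$.
\end{cor}

\begin{proof}
Apply Proposition \ref{support} to the small lattices $I_{t+1}\cO_t$ for $1\leq t<n$.
It shows that the fibre of $\RG(\cB,\cO_\perf)\to\RG(\cB_n,\cO_\perf)$ lies in
$D^{\geq n+1}$. A complex of $k$-vector spaces is split, so this remains true after
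taking the completed tensor product with $C$. The result is the relative cohomology
of $(\cB_C,BG)$ with coefficients in $\cO$. The Artin--Schreier sequence gives the case
$M=\F_p$. The cohomology of a simplicial affinoid perfectoid space commutes with direct
sums of constant sheaves, and the general case follows by extensions.
\end{proof}

\section{The calculation in large height}

We now fix the stratum and the cohomological degree and let $n$ grow.

\begin{lem}\label{linear}
Fix $s$ and $t$. For large $n$ there is an isomorphism
$$
H^s(\GL_{n-t}(\Z_p),\F_p)\otimes k\cong H^s(\cX,\cC_t)\ .
$$
In particular $H^s(\cX,\cC_t)$ is finite. Frobenius acts bijectively on it and $\s_t$
acts trivially.
\end{lem}

\begin{proof}
The fibre of $\cB\to\cM$ over $H_t$ is $B(V_t\rtimes\GL_r(\Z_p))$. So Theorem
\ref{lefschetz} identifies $H^s(\cX,\cC_t)$ with $H^s(V_t\rtimes\GL_r(\Z_p),k)$ for $s<n$.
Representations of $V_t$ are discrete modules over the ring of functions on
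$(H_t^\vee)^r$, where $H_t^\vee$ is the dual $p$-divisible group. This group is \'etale if
$t=1$ and is a formal Lie group of dimension $t-1$ otherwise. In both cases
$$
H^b(V_t,k)\cong{\textstyle\bigwedge^b}(\Lie H_t^\vee\otimes k^r)\ .
$$

For $b>0$ this is a functor of degree at most $b$ in $k^r$ which vanishes at zero. By
Betley's theorem \cite{Bet}, the stable homology of the general linear groups of a
commutative ring with coefficients in such a functor is zero. By van der Kallen's
theorem \cite{vdK}, the stable range for the local rings $\Z/p^l$ depends only on $b$ and
the homological degree. Dualize, using the inverse transpose to adjust the variance,
and take the colimit over $l$. We obtain
$H^a(\GL_r(\Z_p),H^b(V_t,k))=0$ for fixed $a$ and $b>0$ and large $r$.

The Hochschild--Serre spectral sequence now shows that inflation from $\GL_r(\Z_p)$ is
an isomorphism in degree $s$. Classes inflated from the finite group
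$H^s(\GL_r(\Z_p),\F_p)$ are fixed by Frobenius and by $\s_t$.
\end{proof}

The next step is to show that these classes are the constants. There is a map of
simplicial stacks $\cX_\bullet\to\cM\times G^\bullet$. For a sheaf $N$ on $\cM$ let
$\Delta(N)$ be the cone of the induced map
$$
\RG(\cM,N)\otimes C(G^\bullet,\Z)\longrightarrow\RG(\cX,N)\ .
$$
Lemma \ref{devissage} applies to $\Delta$. Both sides are computed from sections over
flat $\cM$-schemes, so $\Delta$ is also natural for additive maps such as $p$-th powers.

\begin{thm}\label{constants}
Fix $s$ and $t\geq1$. Then $\Delta(\cC_t)\in D^{\geq s}$ for all sufficiently large $n$.
\end{thm}

\begin{proof}
We use induction on $s$, for all $t$ at once; the case $s=-1$ is trivial. Given $s$ and
$t$, take $n$ so large that $\Delta(\cC_i)\in D^{\geq s}$ for $t\leq i\leq t+s+2$, and that
Lemma \ref{linear} holds in degree $s$ for $t$ and $t+1$. Put $\Psi_i=H^s\Delta(\cC_i)$. We
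have to show that $\Psi_t=0$.

Since $\RG(\cM,\cC_i)=k$, there is an exact sequence
$$
H^s(G,k)\to H^s(\cX,\cC_i)\to\Psi_i\to H^{s+1}(G,k)\ .
$$
So for $i=t,t+1$ the group $\Psi_i$ is finite, Frobenius is bijective on it, and as a
representation of $\s_i$ it is an extension of trivial representations. By Lemma
\ref{devissage}.a the functor $H^s\Delta$ is left exact on representations of $\s_i$.
Therefore
$$
H^s\Delta(v_t^{-1}\cO_t)=(\Psi_t)^{\s_t}\ .
$$
It is enough to show that this group is zero. Each of its elements is fixed by some
power of Frobenius. Consider the exact sequence
\begin{equation}\label{three}
H^s\Delta(\cO_t)\longrightarrow H^s\Delta(v_t^{-1}\cO_t)\longrightarrow
H^s\Delta(v_t^{-1}\cO_t/\cO_t)\ .
\end{equation}
We will show that Frobenius is nilpotent on the first group and has no non-zero
periodic element in the third. The theorem follows from this.

By connectivity of the cobar complex of $BP_*/I_t$ we have $\RG(\cM,\cO_t)=k$. Hence
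$\Delta(\cO_t)$ is the cohomology of $G$ with coefficients in the maximal ideal of
$\Lambda/I_t$. Frobenius is nilpotent on it by Lemma \ref{finite}.

For the third group, let $N^0=\omega^i\otimes\cO_{t+1}$ with $i\in\Z$, and form the
chromatic resolution
$$
0\to N^j\to v_{t+1+j}^{-1}N^j\to N^{j+1}\to0\ .
$$
By Lemma \ref{devissage}.a, $\Delta$ takes the middle term into $D^{\geq s}$ for
$j\leq s+1$. As $\Delta(N^{s+2})\in D^{\geq-1}$, it follows that $\Delta(N^1)$ and
$\Delta(N^0)$ lie in $D^{\geq s}$. A generator of $\omega$ at the point $H_{t+1}$ embeds
$v_{t+1}^{-1}N^0$ in $\cC_{t+1}$, compatibly with $p$-th powers, and we get injections
$$
H^s\Delta(\omega^i\otimes\cO_{t+1})\subseteq H^s\Delta(v_{t+1}^{-1}N^0)\subseteq\Psi_{t+1}\ .
$$
In particular the $p$-th power map
\begin{equation}\label{symbol}
H^s\Delta(\omega^i\otimes\cO_{t+1})\longrightarrow H^s\Delta(\omega^{pi}\otimes\cO_{t+1})
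\end{equation}
is injective.

Now let $P_a\subseteq v_t^{-1}\cO_t/\cO_t$ be the subsheaf of poles of order at most $a$.
Each $P_a/P_{a-1}$ has the form $\omega^i\otimes\cO_{t+1}$. So the groups $H^s\Delta(P_a)$
form an exhaustive filtration of the third group of \eqref{three} by subgroups, with
$P_0=0$. An element of exact filtration $a\geq1$ has non-zero image in
$H^s\Delta(P_a/P_{a-1})$. By \eqref{symbol}, its Frobenius has exact filtration $pa$. Such
an element is not periodic.
\end{proof}

We can now pass from algebra to topology.

\begin{proof}[Proof of Theorem \ref{inject}]
By the Hopkins--Ravenel theorem \cite{Rav}, $L_m$ is smashing and $L_mS^0$ is
$E(m)$-nilpotent. So there is an integer $s_0$ such that, in any $E(m)$-local spectrum,
the homotopy classes of $E(m)$-Adams filtration greater than $s_0$ vanish. Put
$b=e+s_0+1$. By Theorem \ref{constants} we may take $n\geq m$ so large that
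$\Delta(\cC_t)\in D^{\geq b}$ for $1\leq t\leq m$.

Let $Q^\bullet$ be the cofibre of $A^\bullet\wedge Y\to B^\bullet\wedge Y$. Fix an internal
degree $q$, and let $N$ be the sheaf on $\cM$ defined by the comodule
$MU_*(E(m)\wedge Y)$, shifted by $q$. This is the extended comodule on $E(m)_*Y$, so
$\RG(\cM,N)=\W\otimes E(m)_qY$. As $B^j$ is Landweber exact, the map
$$
E(m)_q(A^\bullet\wedge Y)\longrightarrow E(m)_q(B^\bullet\wedge Y)
$$
is the map whose cone is $\Delta(N)$. It is injective in each cosimplicial degree,
because $\Spec E_0$ covers the heights at most $m$. Lemma \ref{devissage}.b applies to
$N$ with $a=1$. We conclude that the cochain complex $E(m)_*Q^\bullet$ has no cohomology
in degrees less than $b$.

It follows that $\Tot_{j+1}Q^\bullet\to\Tot_jQ^\bullet$ is zero in $E(m)$-homology for $j<b$.
Indeed, if a class on $\Tot_{j+1}$ vanishes on $\Tot_{i-1}$, with $i\leq j$, then its image
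on $\Tot_i$ is represented by an $i$-cocycle. This is a coboundary, so that image
vanishes too.

A map which is zero in $E(m)$-homology is zero on Adams $E_2$-terms and so raises Adams
filtration. Therefore the composite
$$
\pi_*L_m\Tot_bQ^\bullet\longrightarrow\pi_*L_m\Tot_eQ^\bullet
$$
is zero. Suppose that $c(x)=0$. Then the image of $x$ in $\pi_*L_m\Tot_b(A^\bullet\wedge Y)$
is the boundary of an element of $\pi_{*+1}L_m\Tot_bQ^\bullet$. So $x$ maps to zero in
$$
\pi_*L_m\Tot_e(A^\bullet\wedge Y)=\W\otimes\pi_*\Tot_eC(G^\bullet,L_mY)\ ,
$$
contrary to the hypothesis.
\end{proof}

\section{The stable cohomotopy of $BU$}

Throughout this section $f\colon X\to Y$ is an essential map of finite $p$-torsion
spectra. We omit $\Sigma^\infty$ from the notation.

\begin{prop}\label{BU}
There are a finite $p$-group $\Gamma$, a representation $\rho\colon\Gamma\to\GL_q(\Z)$ and
a stable map $w\colon\Sigma^dBU_+\to X$ such that the composite
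$$
\Sigma^dB\Gamma_+\xrightarrow{\ B\rho\ }\Sigma^dBU_+\xrightarrow{\ w\ }X
\xrightarrow{\ f\ }Y
$$
is essential.
\end{prop}

We go from arbitrary finite groups to symmetric groups and from there to unitary
groups. The first step is a stable, $p$-adic variant of the Kan--Thurston theorem
\cite{KT}.

\begin{lem}\label{KT}
There is a finite group $W$ such that $f$ is non-zero on $\pi_*(BW_+\wedge X)$.
\end{lem}

\begin{proof}
Choose a finite flag complex $K$ which is stably a suspension of the dual of $X$. Then
$f$ is non-zero on $\pi_*(K\wedge X)$, since this group contains the identity of $X$.

The polyhedral product $(S^1,\ast)^K$ is the classifying space of a right-angled Artin
group. Taking $p$-th roots of all coordinates gives the covering space
$(S^1,\mu_p)^K=B\Pi$, where $\Pi$ is a normal subgroup of $p$-power index. The pair
$(D^1,S^0)$ is a retract of $(S^1,\mu_p)$, and $\Sigma K$ is a stable retract of
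$(D^1,S^0)^K$ by \cite{BBCG}. So $f$ is non-zero on $\pi_*(B\Pi_+\wedge X)$.

A right-angled Artin group has the same mod $p$ cohomology as its pro-$p$ completion
\cite{Lor}. By d\'evissage and Shapiro's lemma, the same holds for $\Pi$ and its closure
in this completion. Thus $H^*(\Pi,\F_p)$ is the colimit of the groups $H^*(W,\F_p)$, where
$W$ runs over the finite quotients of the closure. The homotopy groups of $Y$ are finite
$p$-groups, so the Atiyah--Hirzebruch spectral sequence gives
$$
\pi_*(B\Pi_+\wedge Y)\cong\lim_W\pi_*(BW_+\wedge Y)\ .
$$
Any sufficiently large quotient $W$ has the required property.
\end{proof}

For a compact Lie group $L$, let $\pi_*^LX$ be the equivariant homotopy groups of the
genuine $L$-spectrum inflated from $X$. We write $\Phi^H$ for geometric fixed points and
refer to \cite{LMS} for transfers and the tom Dieck splitting. By the Segal conjecture
\cite{Car}, the natural map $\pi_d^LX\to[\Sigma^dBL_+,X]$ is surjective if $L$ is finite,
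and bijective if $L$ is a finite $p$-group. The same holds for $Y$.

\begin{lem}\label{symmetric}
There are $p$-subgroups $H\trianglelefteq P$ of a symmetric group $\Sigma_l$ and a class
$z\in\pi_d^{\Sigma_l}X$ with the following properties.

(a) $H$ contains no transposition.

(b) $z$ lifts to $E\cF_+\wedge X$, where $\cF$ is the family of subgroups subconjugate to
$H$.

(c) $\Phi^H(fz|_P)\neq0$ in $\pi_d^{P/H}Y$.
\end{lem}

\begin{proof}
Let $W$ be as in Lemma \ref{KT}. By Frucht's theorem \cite{Fru}, $W$ is the automorphism
group of a finite connected graph with at least one edge. Let $H$ be the group of
$\F_p$-valued functions on the vertices. It acts by translation on the set
$$
\coprod_{\text{vertices }v}\F_p^{\{v\}}\ \sqcup
\coprod_{\text{edges }\{v,v'\}}\F_p^{\{v,v'\}}\ .
$$
Let $\Sigma_l$ be the symmetric group of this set. A non-zero element of $H$ moves at least
$p^2$ points, which gives (a).

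Let $N$ be the normalizer of $H$ in $\Sigma_l$. It permutes the orbits of $H$, preserving
their sizes and the inclusions among their stabilizers, so it acts on the graph. The
resulting homomorphism $N/H\to W$ has an evident section. Hence there is a class
$\xi\in\pi_d(B(N/H)_+\wedge X)$ with $f\xi\neq0$.

Let $z$ be the image of $\xi$ in the tom Dieck summand of $\pi_d^{\Sigma_l}X$ indexed by
$H$. Then (b) holds, and $\Phi^H(fz)$ is the class $f\xi$ in the summand of $\pi_d^{N/H}Y$
indexed by the trivial group. Let $P$ be a Sylow $p$-subgroup of $N$. On this summand,
restriction to $P/H$ is the transfer of a covering of degree prime to $p$. It is
therefore injective, which proves (c).
\end{proof}

\begin{proof}[Proof of Proposition \ref{BU}]
Let $q=(p-1)l$. The group $A=(C_p)^l$ acts coordinatewise on $\Z[\zeta_p]^l\cong\Z^q$, and
$\Sigma_l$ permutes the coordinates. This defines a representation $\rho$ of
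$\Gamma=A\rtimes P$. The characters of $A$ on $\CC^q$ are distinct: in the character group
$\F_p^l$ they are the non-zero points of the coordinate axes. So $\Gamma$ permutes the
eigenlines of $A$. Thus it lies in the normalizer $L=T\rtimes\Sigma_q$ of a maximal torus
$T\subseteq U(q)$, and $P$ maps to $\Sigma_q$ by the $(p-1)$-fold diagonal.

There is a class $z'\in\pi_d^{\Sigma_q}X$ with $z'|_P=z|_P$. If $p=2$ we take $z'=z$. If $p$
is odd, note that every stable map out of $B\Sigma_l$ extends over $B\Sigma_\infty$
\cite{Sna,Sch}. The $(p-1)$-fold diagonal of $B\Sigma_\infty$ is a stable equivalence at
$p$, because it corresponds to multiplication by $p-1$ on $Q_0S^0$. The Segal conjecture
then provides $z'$.

Let $M=U(q)/L$, the manifold of decompositions of $\CC^q$ into orthogonal lines. The
inflation of $z'$ to $L$ is adjoint to a $U(q)$-map $\Sigma^dM_+\to X$. Composing it with
the equivariant Becker--Gottlieb transfer $S^0\to M_+$ gives a class $y\in\pi_d^{U(q)}X$.
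Let $Q=A\rtimes H$, so that $\Gamma/Q=P/H$. We claim that
\begin{equation}\label{fixed}
\Phi^Q(y|_\Gamma)=\Phi^H(z|_P)\ .
\end{equation}
The functor $\Phi^Q$ takes the transfer of $M$ to the transfer of $M^Q$. The decomposition
into the eigenlines of $A$ is an isolated point of $M^Q$, and it contributes the right side
of \eqref{fixed}. At any other point of $M^Q$, the group $A$ permutes the lines
non-trivially.

If $p$ is odd there is no such point. A non-trivial orbit of lines spans an induced
representation of $A$, whose characters form a coset of a non-zero subgroup of $\F_p^l$.
But for odd $p$ the non-zero points of the coordinate axes contain no affine line.

If $p=2$, then at such a point one of the reflections generating $A$ permutes the lines
non-trivially. A reflection can only do so as a transposition. By Lemma
\ref{symmetric}.a, the permutation group induced by $Q$ is then not in $\cF$. By Lemma
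\ref{symmetric}.b, the map $\Sigma^dM_+\to X$ lifts, fibrewise over $M$, to
$(U(q)\times_LE\cF)_+\wedge X$. The space $U(q)\times_LE\cF$ has no $Q$-fixed points over the
remaining components of $M^Q$, so these contribute zero. This proves \eqref{fixed}.

By \eqref{fixed} and Lemma \ref{symmetric}.c we have $fy|_\Gamma\neq0$. As $\Gamma$ is a
$p$-group, the corresponding map $\Sigma^dB\Gamma_+\to Y$ is essential. Finally, $BU(q)$ is
a stable retract of $BU$ \cite{Sna}, so the map $\Sigma^dBU(q)_+\to X$ defined by $y$ extends
to the required map $w$.
\end{proof}

\section{The generating hypothesis}

It remains to carry the class $w$ from $B\Gamma$ to $BG$. For a $v$-stack $\cZ$ over $C$ and
a bounded above spectrum $P$, let $P^*(\cZ)$ be the cohomology of the constant sheaf $P$.
For the classifying stack of $G$ this is $\pi_{-*}\Tot C(G^\bullet,P)$, and for that of a
finite group it is the usual cohomology of the classifying space.

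Every perfectoid $C$-algebra $R$ has an untilt $R^\sharp$ over $\CC_p$. By a vector bundle
$\cV$ of rank $n$ on $\cZ$ we mean a locally free sheaf over the untilted structure sheaf.
It defines compatible maps from the schemes $\Spec R^\sharp$ to the algebraic stack
$B\GL_n$ over $\CC_p$. Suppose that $\pi_*P$ is a finite $p$-group, and fix an isomorphism
$\CC_p\cong\CC$. Then the \'etale cohomology of $B\GL_n$ with coefficients in $P$ is
$P^*(BU(n))$. So each $w\in P^*(BU)$ has a characteristic class $w(\cV)\in P^*(\cZ)$, which
is natural in $\cZ$ and in $P$.

\begin{proof}[Proof of Theorem \ref{main}]
The group $[X,Y]$ is finitely generated over $\Z_{(p)}$. So $X\to Y\to Y/p^a$ is essential
for large $a$, and then so is $\Sigma^{-1}X/p^b\to X\to Y/p^a$ for large $b$. If this
composite is non-zero on $\pi_dL_{K(n)}$, then so is $f$. We may therefore assume that $X$
and $Y$ are $p$-torsion.

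Choose $\Gamma$, $\rho$ and $w$ as in Proposition \ref{BU}, and desuspend $X$ and $Y$ so that
$d=0$. As the homotopy groups of $Y$ are finite, $f\circ w\circ B\rho$ is essential on a
finite skeleton of $B\Gamma$, say of dimension $e$. By chromatic convergence \cite{Rav}, it
remains essential on this skeleton as a map to $L_mY$ for some $m\geq1$. It is then
essential as a map to
$$
P=\tau_{\leq e}L_mY\ .
$$
None of these choices involves $n$. Now let $n>\max(q,e)$ be large enough for Theorem
\ref{inject} to hold for $m$ and $e$.

A $p$-divisible group of height $n$ over the perfect ring $R^\circ$ has a Dieudonn\'e module,
which is projective of rank $n$ over $W(R^\circ)$. Base change along $W(R^\circ)\to R^\sharp$
defines a vector bundle $\cV$ on $\cB_C$. The Postnikov truncations of $w$ give compatible
classes $w(\cV)\in(\tau_{\leq j}X)^0(\cB_C)$. Since
$X^{BG}=\lim_j(\tau_{\leq j}X)^{BG}$, their restrictions to $BG$ lift to an element
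$$
\alpha\in\pi_0X^{BG}\ .
$$

Let $\beta\in P^0(\cB_C)$ be the image of $w(\cV)$ under the map $\tau_{\leq e}X\to P$
induced by $f$. Its restriction to $BG$ is the image of $f\alpha$. The group $\Gamma$ acts on
the ordinary $p$-divisible group $\bG_1=H_1\times(\Q_p/\Z_p)^{n-1}$, through $\rho$ on the
first $q$ \'etale factors. This gives a map $B\Gamma\to\cB_C$. The bundle $\cV$ pulls back to
the sum of a trivial bundle and the bundle of $\rho$, which is self-dual. So $\beta$ pulls
back to $f\circ w\circ B\rho$, and hence $\beta\neq0$.

The homotopy groups of $P$ vanish above degree $e$ and are killed by a power of $p$. By
Corollary \ref{connected} the first of the two maps
$$
P^0(\cB_C)\longrightarrow\pi_0\Tot C(G^\bullet,P)\longrightarrow
\pi_0\Tot_eC(G^\bullet,P)
$$
is injective. The second is injective because $P$ is $e$-truncated. Therefore $f\alpha$ has
non-zero image in $\pi_0\Tot_eC(G^\bullet,L_mY)$, and Theorem \ref{inject} gives
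$$
f_*c(\alpha)=c(f\alpha)\neq0\qquad\text{in }\ \W\otimes\pi_0L_{K(n)}Y\ .
$$
Thus $f$ is non-zero on $\pi_0L_{K(n)}X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{retract}]
Let $X$ be finite and $p$-local. Let $X\to\Pi$ be the product of all homotopy classes of
maps $X\to\Sigma^dL_{K(n)}S^0$, with $n\geq1$ in the given set. If $g\colon X'\to X$ is an
essential map from a finite spectrum, then Theorem \ref{main}, applied to the dual of $g$,
shows that $X'\to X\to\Pi$ is essential. So the map from the fibre of $X\to\Pi$ to $X$ is
phantom.

The completion $X_p^\wedge$ is the double Brown--Comenetz dual of $X$, and every phantom
map into a Brown--Comenetz dual is null. Hence $X\to X_p^\wedge$ extends over $\Pi$. Since
$\Pi$ is $p$-complete, $X\to\Pi$ extends over $X_p^\wedge$. The composite
$X_p^\wedge\to\Pi\to X_p^\wedge$ is a map under $X$, so it is the identity.
\end{proof}

\begin{rem}
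Theorem \ref{main} cannot be seen on the $E_2$-term of \eqref{descent}; compare \cite{MX}.
Let $X=\CC P^p\wedge S/p$ and let $f=\psi-1$, where $\psi$ is induced by the map of degree
$1+p$ on $H^2(\CC P^p)$. We have $[1+p](x)\equiv x+v_1x^p$ modulo $(p,x^{p+1})$, so $f$ is
essential. On the other hand $\psi$ acts on $(E_n)_*X$ as a central element of $\s_n$, so
$f$ is zero on $H^*(\s_n,(E_n)_*X)$ for every $n$. The non-zero values of $f_*$ provided by
Theorem \ref{main} therefore all involve a jump in filtration.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BBCG} A. Bahri, M. Bendersky, F. R. Cohen and S. Gitler, \emph{The polyhedral
product functor: a method of decomposition for moment-angle complexes, arrangements and
related spaces}, Adv. Math. 225 (2010).

\bibitem{Barthel} T. Barthel, \emph{Auslander--Reiten sequences, Brown--Comenetz duality,
and the $K(n)$-local generating hypothesis}, Algebr. Represent. Theory 20 (2017).

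\bibitem{Bsurvey} T. Barthel, \emph{A short introduction to the telescope and chromatic
splitting conjectures}, arXiv:1902.05046.

\bibitem{BMR} T. Barthel, L. Mann, R. Ray, T. M. Schlank, A. Senger, J. Weinstein and
X. Zhou, \emph{On the chromatic splitting conjecture in coheight $1$}, arXiv:2611.27879.

\bibitem{BSSW} T. Barthel, T. M. Schlank, N. Stapleton and J. Weinstein, \emph{On the
rationalization of the $K(n)$-local sphere}, arXiv:2402.00960.

\bibitem{Bet} S. Betley, \emph{Homology of $\mathrm{Gl}(R)$ with coefficients in a functor
of finite degree}, J. Algebra 150 (1992).

\bibitem{Car} G. Carlsson, \emph{Equivariant stable homotopy and Segal's Burnside ring
conjecture}, Ann. of Math. 120 (1984).

\bibitem{Dev} E. S. Devinatz, \emph{$K$-theory and the generating hypothesis}, Amer. J.
Math. 112 (1990).

\bibitem{DH} E. S. Devinatz and M. J. Hopkins, \emph{Homotopy fixed point spectra for
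closed subgroups of the Morava stabilizer groups}, Topology 43 (2004).

\bibitem{Freyd} P. Freyd, \emph{Stable homotopy}, Proc. Conf. Categorical Algebra
(La Jolla, 1965), Springer, 1966.

\bibitem{Fru} R. Frucht, \emph{Herstellung von Graphen mit vorgegebener abstrakter
Gruppe}, Compositio Math. 6 (1939).

\bibitem{GIZ} I. Gleason, A. B. Ivanov and F. Zillinger, \emph{Meromorphic vector bundles
on the Fargues--Fontaine curve}, arXiv:2307.00887.

\bibitem{GHM} P. G. Goerss, H.-W. Henn and M. Mahowald, \emph{The rational homotopy of the
$K(2)$-local sphere and the chromatic splitting conjecture for the prime $3$ and level
$2$}, Doc. Math. 19 (2014).

\bibitem{Hovey} M. Hovey, \emph{Bousfield localization functors and Hopkins' chromatic
splitting conjecture}, Contemp. Math. 181 (1995).

\bibitem{Ill} L. Illusie, \emph{D\'eformations de groupes de Barsotti--Tate (d'apr\`es
A. Grothendieck)}, Ast\'erisque 127 (1985).

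\bibitem{vdK} W. van der Kallen, \emph{Homology stability for linear groups}, Invent.
Math. 60 (1980).

\bibitem{KT} D. M. Kan and W. P. Thurston, \emph{Every connected space has the homology of
a $K(\pi,1)$}, Topology 15 (1976).

\bibitem{LMS} L. G. Lewis, J. P. May and M. Steinberger, \emph{Equivariant stable homotopy
theory}, Lecture Notes in Math. 1213, Springer, 1986.

\bibitem{Lor} K. Lorensen, \emph{Groups with the same cohomology as their pro-$p$
completions}, J. Pure Appl. Algebra 214 (2010).

\bibitem{MX} S. Ma and Z. Xu, \emph{Generating hypotheses along the motivic deformation},
arXiv:2609.15253.

\bibitem{OA1} OpenAI, \emph{Finite generation for the $K(n)$-local sphere}, preprint,
September 2026, github.com/openai/math.

\bibitem{OA2} OpenAI, \emph{Filtered chromatic splitting at generic primes}, preprint,
September 2026, github.com/openai/math.

\bibitem{OA3} OpenAI, \emph{Counterexamples to weak chromatic splitting: sphere kernels and
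descent exponents}, preprint, September 2026, github.com/openai/math.

\bibitem{Rav} D. C. Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory},
Ann. of Math. Studies 128, Princeton, 1992.

\bibitem{Shodge} P. Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties},
Forum Math. Pi 1 (2013).

\bibitem{Sdiam} P. Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem{Sch} S. Schwede, \emph{Splittings of global Mackey functors and regularity of
equivariant Euler classes}, Proc. Lond. Math. Soc. 125 (2022).

\bibitem{Sna} V. P. Snaith, \emph{Algebraic cobordism and $K$-theory}, Mem. Amer. Math.
Soc. 221 (1979).

\bibitem{Str} M. Strauch, \emph{Galois actions on torsion points of one-dimensional formal
modules}, J. Number Theory 130 (2010).

\end{thebibliography}

\end{document}
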